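\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.2in,centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}
\newcommand{\efg}{\pi_1^{\mathrm{\acute{e}t}}}
\newcommand{\pefg}{\pi_1^{\mathrm{pro\acute{e}t}}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\PU}{\mathrm{PU}}
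\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Sh}{\mathscr{S}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IV}{\mathbb{V}}
\newcommand{\IZ}{\mathbb{Z}}

\title[Fundamental groups of basic loci]{Quasi-isogeny groups and pro-\'etale fundamental groups of basic loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the Caraiani--Scholze torsor identifies the pro-\'etale fundamental group of the basic locus of a Shimura variety with a group of quasi-isogenies, as van den Hove showed it does for the Siegel threefold. At any parahoric level, this holds unless the adjoint group at \(p\) has an unramified unitary factor, of signature \((1,n-1)\) with \(n\geq 3\) at one embedding and definite at the others, on which the level is contained in a hyperspecial subgroup. In that case it fails, because the perfection of the reduced Rapoport--Zink space retracts onto a Fermat curve. Along the way, we decide for every reductive group, cocharacter and parahoric level whether the basic affine Deligne--Lusztig variety has simply connected components.
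\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Newton stratum \(\Sh^b\) in the special fibre of a Shimura variety carries a natural pro-\'etale torsor under the group \(J_b(\IQ_p)\) of self-quasi-isogenies of a \(p\)-divisible group with additional structure. It was introduced by Caraiani and Scholze \cite[Proposition 1.13]{CS} for PEL data at hyperspecial level. Its monodromy on a connected component \(V\) of \(\Sh^b\) is a continuous homomorphism
\[\rho\colon \pefg(V,x)\to J_b(\IQ_p),\]
defined on the pro-\'etale fundamental group of \cite{BS15}. For the supersingular locus of the Siegel threefold and \(p\geq 3\), van den Hove \cite[Theorem 1.1]{vdH} proved that \(\rho\) is an isomorphism from a finitely generated free group onto a group of quasi-isogenies of an abelian surface. That proof uses that \(V\) is a curve with rational components. The aim of this paper is to decide when \(\rho\) is injective in general. On the basic locus there is exactly one obstruction.

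\begin{definition}\label{def exceptional}
Let \(G\) be a connected reductive group over \(\IQ_p\), let \(\mu\) be a conjugacy class of geometric cocharacters, and let \(K\) be a parahoric level. We call \((G,\mu,K)\) \emph{exceptional} if \(G^\ad\) has a simple factor \(\Res_{F/\IQ_p}\PU_n\) such that:
\begin{enumerate}
\item \(n\geq 3\), and \(\PU_n\) is the quasi-split adjoint unitary group for the unramified quadratic extension of \(F\);
\item among the components of \(\mu\) indexed by the embeddings \(F\to\overline{\IQ}_p\), one is the fundamental coweight \(\omega_1\) or \(\omega_{n-1}\), and the others are trivial;
\item the parahoric subgroup of \(\PU_n(F)\) given by \(K\) lies in a hyperspecial subgroup.
\end{enumerate}
We then write \(q\) for the order of the residue field of \(F\).
\end{definition}

For a power \(q\) of \(p\), let \(C_q\) be the Fermat curve of degree \(q+1\) over \(\overline{\IF}_p\); it has genus \(q(q-1)/2>0\). For \(b\) basic, let \(r\) be the sum of the \(\IQ_p\)-ranks of those simple factors of \(J_b^\ad\) on which \(\mu\) is non-trivial. Our main theorem is the following.

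\begin{theorem}\label{main}
Consider a Shimura variety of Hodge type, with parahoric level at \(p\) and neat level away from \(p\), whose basic locus admits Rapoport--Zink uniformization (cf.~Assumption \ref{uniformization}). Let \(V\) be a connected component of the basic locus over \(\overline{\IF}_p\), and \(\Gamma\subset J_b(\IQ_p)\) the group of quasi-isogenies which uniformizes it. Then \(\rho\) has image \(\Gamma\), and the following hold.
\begin{enumerate}
\item The map \(\rho\colon\pefg(V,x)\to\Gamma\) is an isomorphism if and only if \((G,\mu,K)\) is not exceptional.
\item If \((G,\mu,K)\) is exceptional, then \(\ker\rho\) has \(\efg(C_q)\) as a retract, and is not topologically finitely generated.
\item The group \(\pefg(V,x)\) is discrete and free if and only if \((G,\mu,K)\) is not exceptional and \(r\leq 1\).
\end{enumerate}
\end{theorem}

We also show that, in the setting of \cite{CS}, the map \(\rho\) is never injective on a non-basic stratum (Proposition \ref{non-basic}). Siegel data are not exceptional, so we get the following extension of van den Hove's theorem, which is the case \(g=2\), \(p\geq 3\).

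\begin{corollary}\label{siegel}
Let \(p\) be any prime, \(g\geq 2\), and \(N\geq 3\) prime to \(p\). Let \(V_{g,N}\) be the supersingular locus in the moduli space of \(g\)-dimensional principally polarized abelian varieties over \(\overline{\IF}_p\) with symplectic level-\(N\) structure. For \(x=(A,\lambda,\eta)\in V_{g,N}(\overline{\IF}_p)\), the map \(\rho\) identifies \(\pefg(V_{g,N},x)\) with the discrete group of \(p\)-power self-quasi-isogenies of \(A\) preserving \(\lambda\) and \(\eta\). This group is finitely presented of cohomological dimension \(\lfloor g/2\rfloor\), and it is free exactly when \(g\leq 3\).
\end{corollary}

The description of the image of \(\rho\) follows formally from uniformization, cf.~\cite[Remark 1.14]{CS}. The kernel is the fundamental group of a connected component of the affine Deligne--Lusztig variety \(X(\mu,b)_K\), so the substance of Theorem \ref{main} is local. The local result needs no Shimura variety, and no hypothesis on \(p\), \(G\) or \(\mu\) (cf.~Theorems \ref{positive} and \ref{negative}).

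\begin{theorem}\label{local}
Let \((G,\mu,K)\) be arbitrary, and \(b\in B(G,\mu)\) basic. The connected components of \(X(\mu,b)_K\) have trivial pro-\'etale fundamental group if and only if \((G,\mu,K)\) is not exceptional. In the exceptional case, each of them retracts onto the perfection of \(C_q\).
\end{theorem}

The set of connected components of \(X(\mu,b)_K\) was determined by He and Zhou \cite{HZ}. For the special data classified in \cite{GHN}, the space \(X(\mu,b)_K\) is a union of classical Deligne--Lusztig varieties, and in small cases the fundamental group can be read off from this. For instance, when \(G=\mathrm{GU}(1,2)\) at hyperspecial level and \(p\) is odd and inert, Vollaard \cite{Vol} shows that the components are trees of Fermat curves, so that the failure of injectivity is visible there. In general no such description is available.

Let us sketch the proof. We pass to Iwahori level, where Deligne--Lusztig reduction shows that a cover is trivial as soon as it is trivial on a certain configuration of curves. These curves are projective lines and Fermat curves, and they meet like the panels of the Bruhat--Tits building of \(J_b\). Loops in the building are generated in rank two, where we kill them using an ample divisor on a Deligne--Lusztig surface. Thus only the Fermat curves can contribute. If the admissible set is large enough, a chain of ruled surfaces joins the inclusion of such a curve to its composite with Frobenius. A cover then splits over all rational points of the curve, and the Weil bound forces it to be trivial. This use of split points goes back to Ihara \cite{Iha}; see also \cite{FKV}. The chain of ruled surfaces exists in all cases but the exceptional ones. There we write down a retraction, in fact onto every closed stratum of the Bruhat--Tits stratification of \cite{Vol,VW} (Theorem \ref{retraction}).

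In the exceptional case we obtain normal generators of \(\ker\rho\), but not a presentation.

\textbf{Outline.} Section \ref{section recollections} collects the facts we need on geometric covers and affine Deligne--Lusztig varieties. In Section \ref{section covers}, we prove a criterion for simple connectedness, which we check for admissible sets in Section \ref{section admissible}. Section \ref{section unitary} treats the exceptional case and completes the proof of Theorem \ref{local}. In Section \ref{section shimura}, we deduce Theorem \ref{main} and Corollary \ref{siegel}.

\section{Affine Deligne--Lusztig varieties}\label{section recollections}

Put \(k=\overline{\IF}_p\). Until Section \ref{section shimura}, schemes are perfect and locally perfectly of finite type over \(k\), and terms such as smooth, projective or \(\IP^1\) refer to perfections. Perfection does not change fundamental groups. A proper morphism of such schemes which is bijective on \(k\)-points is an isomorphism \cite[Lemma 3.8]{BS17}. In particular, a map on \(k\)-points with projective target and closed graph comes from a morphism.

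The group \(\pefg\) classifies \emph{geometric covers}, i.e., \'etale morphisms satisfying the valuative criterion of properness \cite[\S7]{BS15}. We just call them covers. A cover is \emph{trivial} if each of its connected components maps isomorphically onto a connected component of the base. A connected scheme is \emph{simply connected} if all its covers are trivial.

\begin{lemma}\label{covers}
Let \(Y\to X\) be a cover.
\begin{enumerate}
\item If \(X\) is normal and connected, then \(Y\) is a disjoint union of finite \'etale covers.
\item If \(X'\to X\) is proper and surjective with connected fibres, and \(Y\times_XX'\) is trivial, then \(Y\) is trivial.
\item Sections of \(Y\) over the members of a locally finite closed covering of \(X\) glue, provided they agree at the \(k\)-points of the intersections.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \cite[Lemma 7.4.10]{BS15}. In (2), the map \(Y\times_XX'\to Y\) is bijective on connected components. For (3), note that a section is the same as an open and closed subset of \(Y\) mapping bijectively to the base.
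\end{proof}

Fix \((G,\mu,K)\). Let \(\sigma\) be the Frobenius of \(\breve{\IQ}_p\), and \(\Ii\subset G(\breve{\IQ}_p)\) a \(\sigma\)-stable Iwahori subgroup. The Iwahori--Weyl group is \(W\rtimes\Omega\), where \((W,\IS)\) is the affine Weyl group and \(\Omega\) consists of the elements of length zero. A subset \(T\subseteq\IS\) is \emph{spherical} if the group \(W_T\) it generates is finite. We view \(K\) as a \(\sigma\)-stable spherical subset, with parahoric subgroup \(\Kk\supseteq\Ii\).

The class \(\mu\) determines an orbit of translations \(t^\lambda\) under the finite Weyl group, and \(\Adm(\mu)\) is the set of elements lying below one of them in the Bruhat order. It is contained in \(W\tau\) for a unique \(\tau\in\Omega\), and a lift \(b\) of \(\tau\) represents the basic class of \(B(G,\mu)\). We consider the closed subscheme
\[X(\mu,b)_K=\{g\Kk : g^{-1}b\sigma(g)\in\Kk\Adm(\mu)\Kk\}\]
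of the Witt vector partial affine flag variety \cite{Zhu,BS17}.

Let \(\Ff\) be the neutral component of the full affine flag variety. Its points are the alcoves in the building of \(G^\ad\) over \(\breve{\IQ}_p\), and two of them have a relative position \(\pos(x,y)\in W\). We write \(x\sim_sy\) if \(\pos(x,y)\in\{1,s\}\). A \emph{residue} of type \(T\) is an equivalence class for the relation \(\pos(x,y)\in W_T\). The automorphism \(\Phi(g\Ii)=b\sigma(g)b^{-1}\Ii\) of \(\Ff\) is the Frobenius attached to the inner form \(J_b\) of \(G\). It acts on relative positions by \(\delta=\Ad(\tau)\circ\sigma\). Alcoves and residues stable under \(\Phi\) are called \emph{rational}.

For \(w\in W\), put \(X(w)=\{x\in\Ff:\pos(x,\Phi x)=w\}\). An \emph{ideal} is a finite non-empty subset \(\Theta\subset W\) which is downward closed for the Bruhat order. Then \(X(\Theta)=\bigcup_{w\in\Theta}X(w)\) is closed in \(\Ff\). It is a scheme locally perfectly of finite type \cite{HV}, with projective irreducible components.

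\begin{remark}\label{iwahori}
For the ideal \(\Theta_{\mu,K}=W_K\Adm(\mu)W_K\tau^{-1}\), the scheme \(X(\Theta_{\mu,K})\) is the preimage of \(X(\mu,b)_K\) in \(\Ff\). So it is a bundle of flag varieties over an open and closed subscheme of \(X(\mu,b)_K\). The translates of this subscheme under \(J_b(\IQ_p)\) cover \(X(\mu,b)_K\). Indeed, the Kottwitz map sends \(X(\mu,b)_K\) to \(\Omega^\sigma\), and it sends \(J_b(\IQ_p)\) onto \(\Omega^\sigma\).
\end{remark}

We will use Deligne--Lusztig reduction in the following form. See \cite[\S3]{HZZ} for the method in mixed characteristic.

\begin{proposition}\label{reduction}
Let \(w\in W\) and \(s\in\IS\).
\begin{enumerate}
\item \cite[Corollary 2.5.3]{GH} If \(\ell(sw\delta(s))=\ell(w)\), then \(X(w)\cong X(sw\delta(s))\). If \(\ell(sw\delta(s))=\ell(w)-2\), then a closed subscheme of \(X(w)\) is an \(\IA^1\)-bundle over \(X(sw\delta(s))\), and its complement is a \(\IG_m\)-bundle over \(X(sw)\).
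\item \cite{HN} A sequence of moves \(w\mapsto sw\delta(s)\), none increasing the length, leads from \(w\) to an element of minimal length in its \(\delta\)-conjugacy class.
\item \cite[Theorems 3.5 and 4.8]{He14}, \cite[\S5]{GHN} If \(w\) has minimal length in its \(\delta\)-conjugacy class and \(X(w)\neq\varnothing\), then \(w\in W_T\) for a \(\delta\)-stable spherical \(T\). Hence \(X(w)\) is a disjoint union of classical Deligne--Lusztig varieties, smooth of dimension \(\ell(w)\). By \cite{BR,He08}, they are affine.
\end{enumerate}
\end{proposition}

Finally, we recall the structure of the rational points, cf.~\cite[\S\S1.10, 1.11, 2.6]{Tits}. The rational alcoves are the chambers of the building of \(J_b^\ad\) over \(\IQ_p\). The panels of this building correspond to the rational residues \(P\) whose type is a spherical \(\delta\)-orbit \(O\subseteq\IS\), and we also call such a \(P\) a \emph{panel}. More generally, its spherical residues correspond to the rational residues of spherical type, which are flag varieties of reductive groups over \(\IF_p\).

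For a panel \(P\) of type \(O\) and \(s\in O\), put
\[C_s(P)=\{x\in P:x\sim_s\Phi x\}.\]
This Deligne--Lusztig curve contains all rational alcoves of \(P\), and \(\Phi\) maps it to \(C_{\delta(s)}(P)\). There are two possibilities.
\begin{itemize}
\item The diagram \(O\) has type \(A_1^f\). Then \(C_s(P)\cong\IP^1\).
\item The diagram \(O\) has type \(A_2^f\), with \(s\) adjacent to \(\delta^f(s)\). Then \(C_s(P)\cong C_q\) for \(q=p^f\), the map \(\Phi^{2f}\) is its Frobenius over \(\IF_{q^2}\), and the rational alcoves of \(P\) are its \(q^3+1\) points over \(\IF_{q^2}\). We call \(O\) a \emph{Fermat orbit}.
\end{itemize}

\section{Geometric covers of closed unions of strata}\label{section covers}

In this section we fix an ideal \(\Theta\) and study the covers of \(X(\Theta)\). Let \(X^1(\Theta)\) be the union of the \(X(w)\) with \(w\in\Theta\) and \(\ell(w)\leq 1\). By Proposition \ref{reduction}(3), \(X(s)\) is empty unless the orbit of \(s\) is spherical. So \(X^1(\Theta)\) consists of the rational alcoves and the curves \(C_s(P)\) with \(s\in\Theta\). Distinct curves meet only in rational alcoves.

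\begin{proposition}\label{skeleton}
For every cover \(Y\to X(\Theta)\), the map \(\pi_0(Y|_{X^1(\Theta)})\to\pi_0(Y)\) is bijective. In particular, \(Y\) is trivial if its restriction to \(X^1(\Theta)\) is.
\end{proposition}
\begin{proof}
By Proposition \ref{reduction} and induction on the length, \(X(w)\) has a finite filtration by closed subsets with the following property. Each successive difference is an iterated bundle, with \(a\) fibres \(\IG_m\) and \(c\) fibres \(\IA^1\), over a disjoint union of smooth affine varieties of dimension \(e\), where \(a+2c+e=\ell(w)\). Its connected components \(U\) are normal and affine of dimension \(a+c+e\). If \(\ell(w)\geq 2\), then either \(\dim U\geq 2\), or \((a,c,e)=(0,1,0)\) and \(U\cong\IA^1\).

We can therefore pass from \(X^1(\Theta)\) to \(X(\Theta)\) by finitely many inclusions \(Z'\subset Z\) of closed subsets, such that \(Z\setminus Z'\) is a disjoint union of varieties \(U\) of these two kinds. Let \(U'\) be a connected component of \(Y|_U\), with closure \(\overline{U'}\) in \(Y\). We claim that its boundary \(\overline{U'}\setminus U'\subseteq Y|_{Z'}\) is non-empty and connected.

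Let \(\widetilde U\) be the normalization of the closure of \(U\). By Lemma \ref{covers}(1), \(U'\) is the preimage of \(U\) in a connected component \(\widetilde U'\) of \(Y\times_{X(\Theta)}\widetilde U\), and \(\widetilde U'\) is finite \'etale over \(\widetilde U\). So \(\widetilde U'\) is a normal projective variety, \(U'\) is affine, and \(\widetilde U'\setminus U'\) maps onto the boundary. If \(U\cong\IA^1\), then \(\widetilde U'\cong\widetilde U\cong\IP^1\), and \(\widetilde U'\setminus U'\) is a point. Otherwise we use that the complement of a non-empty affine open in a complete variety of dimension at least two is non-empty and connected \cite[Corollary II.6.2]{Har}. This proves the claim.

The closures \(\overline{U'}\) form a locally finite family, since \(Y\) is locally topologically noetherian. Hence every open and closed subset of \(Y|_{Z'}\) extends uniquely to one of \(Y|_Z\), by adding those \(U'\) whose boundary it contains.
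\end{proof}

\begin{remark}\label{components}
Taking \(Y=X(\Theta)\) shows that each connected component of \(X(\Theta)\) contains a rational alcove. Two rational alcoves lie in the same component exactly when they are joined by a gallery of panels whose types meet \(\Theta\). Compare \cite{HZ}.
\end{remark}

Next we compare the curves with each other. For distinct \(s,t\in\IS\), put \(S_{st}=X(\{1,s,t,st\})\). For \(x\in S_{st}\) there is a unique alcove \(\psi(x)\) with
\[x\sim_s\psi(x)\sim_t\Phi x.\]
This defines a morphism \(\psi\colon S_{st}\to\Ff\), the cyclic shift from the proof of \cite[Theorem 1.6]{DL}.

\begin{lemma}\label{shift}
The map \(\psi\) is the identity on \(X(\{1,t\})\) and equals \(\Phi\) on \(X(\{1,s\})\). If \(t\neq\delta(s)\), it is an isomorphism onto \(S_{t\delta(s)}\). If \(t=\delta(s)\), it is a \(\IP^1\)-bundle over \(X(\{1,t\})\).
\end{lemma}
\begin{proof}
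The first assertion is clear. For \(y=\psi(x)\) we have \(y\sim_t\Phi x\sim_{\delta(s)}\Phi y\). Suppose \(t\neq\delta(s)\). Then \(y\in S_{t\delta(s)}\), and the inverse of \(\psi\) sends \(y\) to \(\Phi^{-1}z\), where \(z\) is the unique alcove with \(y\sim_tz\sim_{\delta(s)}\Phi y\). Suppose \(t=\delta(s)\). Then \(y\sim_t\Phi y\). Conversely, if \(y\sim_t\Phi y\) and \(x\sim_sy\), then \(\Phi x\sim_t\Phi y\sim_ty\). So the fibre over \(y\) is the whole line \(\{x:x\sim_sy\}\).
\end{proof}

\begin{definition}
\begin{enumerate}
\item The ideal \(\Theta\) is \emph{full} if it contains \(st\) or \(ts\), for all distinct \(s,t\in\Theta\cap\IS\) such that \(st\) has finite order.
\item Let \(O\) be an orbit of type \(A_1^f\) or \(A_2^f\). For distinct \(s,t\in O\), we draw an \emph{arrow} \(s\to t\) \emph{of length \(j\)} if \(st\in\Theta\) and \(t=\delta^j(s)\) with \(0<j\leq f\).
\item A Fermat orbit of type \(A_2^f\) is \emph{cyclic} for \(\Theta\) if it contains a directed cycle of arrows of total length \(2f\).
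\end{enumerate}
\end{definition}

If \(\Theta\) is full, then any two distinct elements of \(O\cap\Theta\) are joined by an arrow in at least one direction.

\begin{lemma}\label{arrow}
Let \(Y\) be a cover of \(X(\Theta)\), let \(P\) be a panel of type \(O\), and let \(s\to t\) be an arrow of length \(j\) in \(O\). Then there is an isomorphism
\[Y|_{C_s(P)}\cong(\Phi^j)^*\big(Y|_{C_t(P)}\big)\]
which is the identity on the fibres over the rational alcoves of \(P\).
\end{lemma}
\begin{proof}
For \(0<i<j\), the reflection \(\delta^i(s)\) differs from \(t\) and commutes with it. So Lemma \ref{shift} gives maps
\[S_{st}\cong S_{\delta(s)t}\cong\dots\cong S_{\delta^{j-1}(s)t}\to X(\{1,t\}),\]
all of which respect the panels of type \(O\). We obtain a \(\IP^1\)-bundle \(\pi\colon S_{st}\cap P\to C_t(P)\), which is the identity on \(C_t(P)\) and equals \(\Phi^j\) on \(C_s(P)\). Every cover of a ruled surface is pulled back from its base. Hence there is an isomorphism \(Y|_{S_{st}\cap P}\cong\pi^*(Y|_{C_t(P)})\) which is the identity over \(C_t(P)\), and in particular over the rational alcoves. Now restrict it to \(C_s(P)\).
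\end{proof}

\begin{proposition}\label{generation}
Assume \(\Theta\) is full. Let \(Y\) be a cover of \(X(\Theta)\) which is trivial on \(C_s(P)\) whenever \(s\in\Theta\) lies in a Fermat orbit. Then \(Y\) is trivial.
\end{proposition}
\begin{proof}
The remaining curves of \(X^1(\Theta)\) are projective lines, so \(Y\) is trivial on every \(C_s(P)\) with \(s\in\Theta\). Let \(P\) be a panel whose type \(O\) meets \(\Theta\). For rational alcoves \(c,c'\in P\), transport along \(C_s(P)\) gives a bijection of fibres \(Y_c\to Y_{c'}\). By Lemma \ref{arrow} and fullness, it does not depend on \(s\in O\cap\Theta\). We can thus transport fibres along all galleries whose types meet \(\Theta\).

By Lemma \ref{covers}(3) and Proposition \ref{skeleton}, it suffices to show that transport along a closed gallery of this kind is the identity. The rational alcoves in a component of \(X^1(\Theta)\) form a residue of a building, which is again a building. By a theorem of Tits \cite[Theorem 4.3]{Ron}, a closed gallery in a building can be reduced to the trivial one by modifications inside residues of rank at most two. Non-spherical residues of rank two are trees. So we may assume that our gallery lies in a rational residue \(R\) of spherical type \(O\cup O'\), where \(O\neq O'\) are orbits meeting \(\Theta\).

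After possibly exchanging \(O\) and \(O'\), fullness gives \(s\in O\) and \(t\in O'\) with \(st\in\Theta\). Then \(S=S_{st}\cap R\) is a smooth projective surface \cite[\S\S9.10, 9.11]{DL}. Its boundary \(\partial S=S\setminus X(st)\) is the union of all curves \(C_s(P)\) and \(C_t(P')\) in \(R\), and is connected. It is enough to show that \(Y|_S\) is trivial.

Fix a rational alcove \(c_0\in R\). The alcoves of the flag variety \(R\) which are not opposite to \(c_0\) form the support of an ample divisor. Let \(D\) be its intersection with \(S\). The element \(st\) is a twisted Coxeter element of \(W_{O\cup O'}\), so every point of \(X(st)\cap R\) is opposite to \(c_0\), by \cite[Corollary 2.5]{Lus}. Thus \(D\subseteq\partial S\). It follows that \(D\) supports an ample divisor on \(S\), and is a union of boundary curves. Every component of \(S\) meets \(D\), so \(S\) is connected.

The rational alcoves of \(R\) are the chambers of a generalized polygon. Those lying in \(D\) are not opposite to \(c_0\), so each such \(c\) is joined to \(c_0\) by a unique minimal gallery. Use it to identify \(Y_c\) with \(Y_{c_0}\). Consider a curve in \(D\), lying in a panel \(P\), and let \(c\) be the rational alcove of \(P\) nearest to \(c_0\). The minimal gallery from \(c_0\) to any other rational alcove of \(P\) is that of \(c\), followed by one step in \(P\). So our identifications are compatible with transport along this curve. By Lemma \ref{covers}(3), \(Y|_D\) is trivial.

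A connected component \(Y'\) of \(Y|_S\) is a smooth projective surface, finite over \(S\). The preimage of \(D\) in \(Y'\) supports an ample divisor, and is therefore connected. As it is a trivial cover of \(D\), the degree of \(Y'\to S\) is one.
\end{proof}

\begin{theorem}\label{criterion}
Assume that \(\Theta\) is full, and that every Fermat orbit meeting \(\Theta\) is cyclic. Then the connected components of \(X(\Theta)\) are simply connected.
\end{theorem}
\begin{proof}
Let \(Y\) be a cover, and \(P\) a panel whose type \(O\) is a Fermat orbit meeting \(\Theta\). By Proposition \ref{generation} and Lemma \ref{arrow}, it suffices to show that \(Y\) is trivial on \(C_s(P)\cong C_q\) for one \(s\in O\cap\Theta\). Take \(s\) on a cycle of total length \(2f\). Composing the isomorphisms of Lemma \ref{arrow} along the cycle gives
\[Y|_{C_q}\cong(\Phi^{2f})^*(Y|_{C_q}),\]
and this is the identity over \(C_q(\IF_{q^2})\). Each connected component \(Y'\) of \(Y|_{C_q}\) meets these fibres, so it is preserved. Hence \(Y'\) descends to a geometrically connected finite \'etale cover of \(C_q\) over \(\IF_{q^2}\), in which all \(q^3+1\) rational points split completely.

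Let \(m\) be its degree and \(g'\) its genus, so that \(2g'-2=m(q^2-q-2)\). The Weil bound gives
\[m(q^3+1)\leq q^2+1+2g'q=(q+1)^2+m(q^3-q^2-2q).\]
This says \(m(q+1)^2\leq(q+1)^2\), so \(m=1\).
\end{proof}

\section{Admissible sets}\label{section admissible}

We now check the hypotheses of Theorem \ref{criterion} for \(\Theta_{\mu,K}\). Let \(\IS_i\) be the connected components of the diagram \(\IS\). The group \(W_i=W_{\IS_i}\) is the affine Weyl group of an irreducible reduced root system \(\Sigma_i\). The translations \(t^\lambda\) attached to \(\mu\) act on its apartment through a Weyl orbit \(\Lambda_i\) of coweights of \(\Sigma_i\). We call \(\IS_i\) \emph{active} if \(\Lambda_i\neq\{0\}\). On an inactive component, \(\tau\) acts trivially. We have \(\Adm(\mu)\tau^{-1}=\prod_i\Theta_i\), where \(\Theta_i\subset W_i\) is the ideal generated by the affine transformations
\[w_\lambda\colon v\mapsto\tau^{-1}(v)+\lambda,\qquad\lambda\in\Lambda_i.\]
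Likewise, \(\Theta_{\mu,K}\) is a product over the components, whose factor at an inactive component is \(W_{K\cap\IS_i}\).

For \(s\in\IS_i\), let \(v_s\) be the vertex of the base alcove of \(W_i\) opposite to the wall of \(s\). Its stabilizer in \(W_i\) is the group \(W_{\hat s}\) generated by \(\IS_i\setminus\{s\}\).

\begin{lemma}\label{length two}
Let \(\IS_i\) be active.
\begin{enumerate}
\item The ideal \(\Theta_i\) contains \(\IS_i\) and is full.
\item Let \(s,t\in\IS_i\) be such that \(st\) has order three and \(st\notin\Theta_i\). Then \(t=\tau s\tau^{-1}\), the system \(\Sigma_i\) has type \(A_{n-1}\) with \(n\geq3\), and \(\Lambda_i\) is the orbit of \(\omega_1\) or \(\omega_{n-1}\).
\end{enumerate}
\end{lemma}
\begin{proof}
The elements of \(\Lambda_i\) span the ambient vector space and sum to zero. In particular, \(|\Lambda_i|\geq|\IS_i|\).

(1) If \(s\not\leq w_\lambda\), then \(w_\lambda\) fixes \(v_s\), so \(\lambda=v_s-\tau^{-1}(v_s)\). Thus each \(s\) lies below all \(w_\lambda\) but at most one, and so \(s\in\Theta_i\). If \(s\neq t\) and \(st\) has finite order, then \(|\IS_i|\geq3\). Some \(w_\lambda\) then lies above both \(s\) and \(t\), hence above \(st\) or \(ts\).

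(2) In a reduced word for \(w_\lambda\), no letter \(s\) precedes a letter \(t\). So \(w_\lambda=uu'\) with \(u\in W_{\hat s}\) and \(u'\in W_{\hat t}\). With \(e=\tau^{-1}(v_t)-v_s\), we get
\[\lambda+e=w_\lambda(v_t)-v_s=u(v_t)-u(v_s),\]
which is a Weyl conjugate of \(v_t-v_s\). For an invariant inner product, both \(|\lambda+e|\) and \(|\lambda|\) are thus independent of \(\lambda\in\Lambda_i\), and so is \((\lambda,e)\). Summing over \(\Lambda_i\) shows that this constant is zero, so \(e=0\). Hence \(t=\tau s\tau^{-1}\) and \(v_t-v_s\in\Lambda_i\).

Write the relation between the simple affine roots as \(\sum_{z\in\IS_i} n_za_z=1\). Since \(v_t-v_s\) is a coweight, \(1/n_t=a_t(v_t)-a_t(v_s)\) is an integer. So \(n_t=1\), and likewise \(n_s=1\). Two adjacent nodes with label one occur only in type \(A_{n-1}\), and here \(n\geq3\) as \(st\) has order three. With \(v_s\) as the origin, \(v_t\) is \(\omega_1\) or \(\omega_{n-1}\).
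\end{proof}

\begin{lemma}\label{diagram}
The triple \((G,\mu,K)\) is exceptional if and only if some \(\sigma\)-orbit of components of \(\IS\), of length \(f\) say, contains exactly one active component \(\IS_1\), and:
\begin{itemize}
\item \(\Sigma_1\) has type \(A_{n-1}\) with \(n\geq 3\), and \(\Lambda_1\) is the orbit of \(\omega_1\) or \(\omega_{n-1}\);
\item \(\sigma^f\) acts on the \(n\)-gon \(\IS_1\) as a reflection fixing a node \(s\notin K\).
\end{itemize}
\end{lemma}
\begin{proof}
The orbits of components correspond to the simple factors \(\Res_{F/\IQ_p}G'\) of \(G^\ad\), with \(G'\) absolutely simple, and \(f\) is the residue degree of \(F\). By the tables in \cite[\S4]{Tits}, the diagram is an \(n\)-gon exactly when \(G'_{\breve F}\cong\mathrm{PGL}_n\). In that case \(\sigma^f\) is a reflection with a fixed node exactly when \(G'\) is the quasi-split unramified unitary group, and the fixed nodes give the hyperspecial vertices of the base alcove. Finally, the dominant element of \(\Lambda_i\) is then the sum of the dominant components of \(\mu\) over the embeddings of \(F\) with a given restriction to the maximal unramified subfield. It remains to note that a fundamental coweight is not a sum of two non-zero dominant coweights.
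\end{proof}

\begin{theorem}\label{positive}
The ideal \(\Theta_{\mu,K}\) is always full. If \((G,\mu,K)\) is not exceptional, then the connected components of \(X(\mu,b)_K\) are simply connected.
\end{theorem}
\begin{proof}
Put \(\Theta=\Theta_{\mu,K}\). It is full by its product structure and Lemma \ref{length two}(1). By Remark \ref{iwahori}, Lemma \ref{covers}(2) and Theorem \ref{criterion}, we must show that a Fermat orbit \(O\) meeting \(\Theta\) is cyclic. Let \(|O|=2f\), and note that \(\delta^f\) preserves each component meeting \(O\).

Suppose \(O\) meets no active component. Then \(O\) is a \(\sigma\)-orbit meeting \(K\), so \(W_O\subseteq W_K\subseteq\Theta\), and \(s\to\delta^f(s)\to s\) is a cycle.

Suppose \(O\) meets at least two active components. Choose \(s\in O\) and \(0<j<f\) such that \(s\) and \(\delta^j(s)\) lie in different active components. By the product structure of \(\Theta\), we have the cycle
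\[s\to\delta^j(s)\to\delta^f(s)\to\delta^{f+j}(s)\to s.\]

Suppose finally that \(O\) meets exactly one active component \(\IS_1\). Take \(s\in O\cap\IS_1\) and \(t=\delta^f(s)\). If \(st\) and \(ts\) both lie in \(\Theta\), then \(s\to t\to s\) is a cycle. Otherwise we may assume \(st\notin\Theta\). Then \(s\notin K\), because \(t\in\Theta\) and \(W_K\Theta=\Theta\). Moreover, Lemma \ref{length two}(2) applies, so \(\IS_1\) is an \(n\)-gon, on which \(\delta^f\) is the reflection exchanging \(s\) and \(t\). A reflection is not a power of any other symmetry of the \(n\)-gon, so the orbit of \(\IS_1\) has length \(f\). Since \(\tau\) acts trivially on the other components of this orbit, \(\delta^f=\Ad(\tau)\circ\sigma^f\) on \(\IS_1\). Now \(\Ad(\tau)\) is a rotation sending \(s\) to \(t\), so \(\sigma^f\) is a reflection fixing \(s\). By Lemma \ref{diagram}, the triple is exceptional, contrary to our assumption.
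\end{proof}

\section{The unitary case}\label{section unitary}

In this section we construct the retractions, starting over a finite field. Let \(Q\) be a non-degenerate hermitian space of dimension \(2d+1\) over \(\IF_{q^2}\). Extend its form \(h\) to \(Q_k\), linearly in the first variable and \(q\)-linearly in the second. Let \(\varphi\) be the \(q^2\)-Frobenius of \(Q_k\), so that \(h(\varphi u,v)=h(v,u)^q\). For a subspace \(U\), put \(U^\perp=\{v:h(v,U)=0\}\). Then \(U^{\perp\perp}=\varphi U\). Consider the projective variety
\[Z(Q)=\{U\subset Q_k:\dim U=d,\ U\subset U^\perp\},\]
which is \(C_q\) for \(d=1\).

Let \(N\subset Q_k\) be \(\varphi\)-stable and totally isotropic. We identify \(Z(N^\perp/N)\) with \(\{U:U\supseteq N\}\subseteq Z(Q)\). For any \(U\in Z(Q)\), the subspace \(N+(U\cap N^\perp)\) is totally isotropic. The pairing between \(U\) and \(N\) has rank at most \(\dim N/(N\cap U)\), so this subspace has dimension at least \(d\), hence exactly \(d\). It does not depend continuously on \(U\) in general, but a Frobenius twist corrects this. For \(d=2\), projections of this kind are studied by Cheng \cite{Che}.

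\begin{lemma}\label{finite retraction}
The map
\[r_N\colon Z(Q)\to Z(N^\perp/N),\qquad U\mapsto\varphi^{-\dim N/(N\cap U)}\big(N+(U\cap N^\perp)\big),\]
is a morphism of perfect schemes.
\end{lemma}
\begin{proof}
For a \(\varphi\)-stable \(N_1\subset N\), the modular law gives \(r_N=r_{N/N_1}\circ r_{N_1}\). So we may assume \(N=ky\) with \(y\in Q\). The map \(r_N\) is the identity on the closed locus where \(y\in U\), and a morphism on its complement. To see that its graph is closed, let \(R=k[[z]]\), with maximal ideal \(\mathfrak m\), and let \(U\subset Q_R\) be a totally isotropic direct summand of rank \(d\). Suppose \(y\) lies in the special fibre \(\bar U\), but not in the generic fibre \(U_\eta\). We must show that \(N+(U_\eta\cap N^\perp)\) specializes to \(\varphi\bar U\).

Write \(Q=\langle y,y^*\rangle\perp Q'\), with \(y^*\) isotropic and \(h(y,y^*)=1\). Then \(\bar U=ky\oplus U'\) with \(U'\in Z(Q')\). We can choose a basis of \(U\) of the form
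\[u_0=y+v_0+c_0y^*,\qquad u_i=v_i+c_iy^*\quad(1\leq i<d),\]
where all \(c_i\in\mathfrak m\), where \(v_0\in\mathfrak mQ'_R\), and where \(v_1,\dots,v_{d-1}\in Q'_R\) lift a basis of \(U'\). After modifying \(u_0\), we may assume that \(v_0\) lies in a complement of \(\sum_{i\geq1}Rv_i\). Isotropy gives, for \(i\geq1\),
\[c_i=-h(v_i,v_0),\qquad c_i^q=-h(v_0,v_i),\qquad c_0(1+c_0^{q-1})=-h(v_0,v_0).\]
If \(v_0=0\), then \(u_0=y\), which is excluded. So \(v_0=\epsilon v\) with \(0\neq\epsilon\in\mathfrak m\) and \(\bar v\notin U'\). The equations become
\[c_i=-\epsilon^qh(v_i,v),\qquad h(v,v_i)=-c_i^q/\epsilon\in\mathfrak m,\qquad c_0/\epsilon=-\epsilon^q\,\frac{h(v,v)}{1+c_0^{q-1}}.\]
Taking orthogonals in \(Q'_k\), the second one shows that \(U'^\perp=U'\oplus k\bar v\).

Now \(U_\eta\cap N^\perp\) consists of the vectors of \(U_\eta\) with vanishing \(y^*\)-coordinate. Using the basis \(u_0/\epsilon,u_1,\dots,u_{d-1}\), we see that its projection to \(Q'\) is the generic fibre of the kernel of the linear form
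\[Rv\oplus\bigoplus_{i\geq1}Rv_i\to R,\qquad v\mapsto-c_0/\epsilon^{q+1},\quad v_i\mapsto-c_i/\epsilon^q.\]
By the first and third equations, this form reduces to \(h(-,\bar v)\) on \(U'^\perp\). The kernel of the reduction is
\[U'^\perp\cap\bar v^\perp=(U'\oplus k\bar v)^\perp=U'^{\perp\perp}=\varphi U'.\]
This is a hyperplane in \(U'^\perp\), so it is the specialization of the generic kernel. Adding \(N\) gives \(\varphi\bar U\), as required.
\end{proof}

Now let \(F/\IQ_p\) be finite, with uniformizer \(\varpi\) and residue field \(\IF_q\). Let \(E/F\) be the unramified quadratic extension, and \((\IV,h)\) a non-degenerate hermitian space over \(E\). As before, extend \(h\) to \(\IV\otimes_E\breve F\), and let \(\varphi\) be the Frobenius over \(E\). For a lattice \(M\subset\IV\otimes_E\breve F\), put \(M^\vee=\{v:h(v,M)\subseteq\mathcal O_{\breve F}\}\), so that \(M^{\vee\vee}=\varphi M\). Consider the closed subscheme
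\[\Nn=\{M:M\subset M^\vee,\ \len(M^\vee/M)=1\}\]
of the affine Grassmannian, and assume it is non-empty. For \(F=\IQ_p\) and \(p\) odd, it is the perfection of a connected component of the reduced Rapoport--Zink space of \cite{Vol,VW}.

A \emph{vertex lattice} is a \(\varphi\)-stable lattice \(L\) with \(\varpi L^\vee\subseteq L\subseteq L^\vee\). The form \(\varpi h\) makes \(L^\vee/L\) the base change of a hermitian space \(Q_L\) over \(\IF_{q^2}\). Its dimension is odd, since \(\Nn\neq\varnothing\). The map \(M\mapsto M/L\) identifies \(\Nn_L=\{M\in\Nn:M\supseteq L\}\) with \(Z(Q_L)\). The next lemma is \cite[Lemma 2.1]{Vol}; we include the argument to cover all \(F\).

\begin{lemma}\label{vertex cover}
The \(\Nn_L\) form a locally finite closed covering of \(\Nn\).
\end{lemma}
\begin{proof}
Local finiteness holds because \(\varpi M\subseteq L\subseteq M\) for \(M\in\Nn_L\). Let \(M\in\Nn\). If \(M\) is \(\varphi\)-stable, it is a vertex lattice. Otherwise \(M^\vee\cap\varphi M^\vee=\varphi M\). Put \(T_{-1}=M\) and \(T_j=M^\vee+\dots+\varphi^jM^\vee\) for \(j\geq0\). These lattices grow by length one at each step, until they reach a \(\varphi\)-stable lattice \(T=T_m\). For \(0\leq j<m\) we have \(T_j\cap\varphi T_j=\varphi T_{j-1}\). Starting from \(\varpi T\subseteq T_{m-1}\), descending induction gives \(\varpi T\subseteq M\). Hence \(L=T^\vee=\bigcap_i\varphi^iM\) contains \(\varpi T=\varpi L^\vee\), and is a vertex lattice contained in \(M\).
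\end{proof}

\begin{theorem}\label{retraction}
For every vertex lattice \(L\), the formula
\[r_L(M)=\varphi^{-\len(L/(L\cap M))}\big(L+(M\cap L^\vee)\big)\]
defines a morphism \(r_L\colon\Nn\to\Nn_L\), which is the identity on \(\Nn_L\). If \(\dim Q_L=3\), and \(L'\) is a vertex lattice with \(L'\cap L^\vee\not\subseteq L\), then \(r_L\) is constant on \(\Nn_{L'}\).
\end{theorem}
\begin{proof}
Let \(L'\) be any vertex lattice. Let \(N\subset L^\vee/L\) be the image of \(L'\cap L^\vee\), and \(N'\subset L'^\vee/L'\) the image of \(L\cap L'^\vee\). Both are \(\varphi\)-stable and totally isotropic, and their orthogonals are the images of \(L^\vee\cap L'^\vee\). So we have isometries
\[N'^\perp/N'\cong\frac{L^\vee\cap L'^\vee}{(L\cap L'^\vee)+(L'\cap L^\vee)}\cong N^\perp/N.\]
Let \(M\in\Nn_{L'}\) and \(U=M/L'\). Under these isometries, \(N'+(U\cap N'^\perp)\) corresponds to the image of \(M\cap L^\vee\). Moreover,
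\[\len\big(L/(L\cap M)\big)=e+\dim N'/(N'\cap U),\qquad e=\len\big(L/(L\cap L'^\vee)\big).\]
Hence the restriction of \(r_L\) to \(\Nn_{L'}\) is the composite
\[Z(Q_{L'})\xrightarrow{r_{N'}}Z(N'^\perp/N')\cong Z(N^\perp/N)\subseteq Z(Q_L)\xrightarrow{\varphi^{-e}}Z(Q_L).\]
This is a morphism by Lemma \ref{finite retraction}. By Lemma \ref{vertex cover}, the graph of \(r_L\) is closed, so \(r_L\) is a morphism. It is clearly the identity on \(\Nn_L\). If \(\dim Q_L=3\) and \(N\neq0\), then \(Z(N^\perp/N)\) is a point.
\end{proof}

\begin{theorem}\label{negative}
Assume \((G,\mu,K)\) is exceptional, and let \(X^\circ\) be a connected component of \(X(\mu,b)_K\). Then \(C_q\) is a retract of \(X^\circ\), and \(\pefg(X^\circ)\) surjects onto \(\efg(C_q)^m\) for every \(m\geq1\).
\end{theorem}
\begin{proof}
Put \(\Theta=\Theta_{\mu,K}\). By Remark \ref{iwahori}, we may assume that \(X^\circ\) is the image of a component of \(X(\Theta)\). Take \(\IS_1\), \(f\) and \(s\) as in Lemma \ref{diagram}, so \(q=p^f\). The node \(t=\tau s\tau^{-1}\) is adjacent to \(s\), and \(\delta^f=\Ad(\tau)\circ\sigma^f\) is the reflection of \(\IS_1\) exchanging them. So the \(\delta\)-orbit \(O\) of \(s\) is a Fermat orbit.

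We first define a morphism \(X^\circ\to\Nn\). The orbit \(\Lambda_1\) is minuscule and contains \(\tau(v_s)-v_s=v_t-v_s\). So \(w_\lambda(v_t)=v_s+\lambda\in W_{\hat s}v_t\) for all \(\lambda\in\Lambda_1\), which means \(w_\lambda\in W_{\hat s}W_{\hat t}\). The set \(W_{\hat s}W_{\hat t}\) is an ideal, and \(s\notin K\), so it contains the \(\IS_1\)-factor of \(\Theta\).

For \(x\in X(\Theta)\), let \(v(x)\) be the vertex of type \(s\) of the alcove \(x\). For \(0<j<f\), the node \(\delta^j(s)=\sigma^j(s)\) lies in an inactive component and not in \(K\), so \(x\) and \(\Phi x\) have the same vertex of this type. By induction, the vertex of type \(t\) of \(\Phi x\) is \(\Phi^fv(x)\). The previous paragraph now says that \(v(x)\) and \(\Phi^fv(x)\) lie in a common alcove.

The relevant factor of \(J_b^\ad\) is \(\Res_{F/\IQ_p}\PU(\IV)\), for a hermitian space \(\IV\) of dimension \(n\) over \(E\). The vertices in question are homothety classes of lattices in \(\IV\otimes_E\breve F\), and \(\Phi^f\) acts by \([M]\mapsto[M^\vee]\). Represent all \(v(x)\) by lattices \(M\) of the same volume. Since \(s\) and \(t\) are adjacent nodes, we can rescale \(h\) so that either \(M\subset M^\vee\) for all \(x\), or \(M^\vee\subset M\) for all \(x\), with colength one. In the second case we replace \(M\) by \(M^\vee\). This gives a morphism \(X(\Theta)\to\Nn\). As \(s\notin K\), it induces a morphism \(v\colon X^\circ\to\Nn\).

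Let \(P\) be a panel of type \(O\). On the component \(\IS_1\), its alcoves are lattice chains
\[\dots\subset L\subset M\subset M'\subset L^\vee\subset\dots\]
in which only \(M\) and \(M'\) and their multiples vary. Here \(L\) is a vertex lattice with \(\dim Q_L=3\). The curve \(C_s(P)\) is identified with the locus \(M'=M^\vee\) in the first case above, and with the locus \(M=M'^\vee\) in the second. In both cases its map to \(\Nn\) is \((M,M')\mapsto M\), an isomorphism onto \(\Nn_L\cong C_q\). Every vertex lattice belongs to the chain of a rational alcove, and all orbits in our simple factor meet \(\Theta\). So by Remark \ref{components}, every \(L\) with \(\dim Q_L=3\) arises from a curve \(C_s(P)\) mapping to \(X^\circ\). Thus \(r_L\circ v\) is a retraction of \(X^\circ\) onto a copy of \(C_q\).

For the last assertion, take a Jordan decomposition \(L=L_0\perp L_1\) over \(\mathcal O_E\), where \(L_0\) is self-dual and \(L_1\) has rank three with \(L_1^\vee=\varpi^{-1}L_1\). The unitary group of \(L_1[1/\varpi]\) is not compact, so \(L_1\) has \(m\) distinct translates \(L_1,\dots,L_m\) under it. For \(i\neq j\) we have \(L_j\not\subseteq L_i\), hence \(L_j\cap\varpi^{-1}L_i\not\subseteq L_i\). By Theorem \ref{retraction}, the retraction attached to \(L_0\perp L_i\) contracts the curve attached to \(L_0\perp L_j\). The product of the \(m\) retractions is therefore a map \(X^\circ\to C_q^m\) whose image on fundamental groups contains each factor \(\efg(C_q)\).
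\end{proof}

Together with Theorem \ref{positive}, this proves Theorem \ref{local}.

\begin{remark}
Since \(\Theta_{\mu,K}\) is always full, Proposition \ref{generation} applies in the exceptional case too. It shows that the conjugates of the images of the groups \(\efg(C_s(P))\), for \(s\in\Theta_{\mu,K}\) in a Fermat orbit, generate a dense subgroup of \(\pefg(X^\circ)\).
\end{remark}

\section{Shimura varieties}\label{section shimura}

Let \((\mathbf G,\mathbf X)\) be a Shimura datum of Hodge type, and \(G=\mathbf G_{\IQ_p}\). Fix a parahoric level \(K\) at \(p\) and a neat level \(\mathsf K^p\subset\mathbf G(\IA_f^p)\). Let \(\Sh\) be the special fibre over \(k\) of an integral model. The usual conventions for the cocharacter \(\mu\) differ by inversion or Frobenius, neither of which affects Definition \ref{def exceptional}.

Let \(b\) be basic, and let \(\Pp\) be the Caraiani--Scholze torsor on \(\Sh^b\). It parametrizes quasi-isogenies, respecting the additional structure, between the universal \(p\)-divisible group and a fixed one. Let \(I\) be the \(\IQ\)-group of self-quasi-isogenies of a basic point which respect its additional structure, so that \(I_{\IQ_p}\cong J_b\).

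\begin{assumption}\label{uniformization}
The basic locus admits Rapoport--Zink uniformization. That is, there is an isomorphism
\[I(\IQ)\backslash\big(X(\mu,b)_K\times\mathbf G(\IA_f^p)/\mathsf K^p\big)\cong(\Sh^b)^{\mathrm{perf}},\]
under which the universal quasi-isogeny trivializes the pullback of \(\Pp\), equivariantly for \(I(\IQ)\). The left side is a finite disjoint union of \'etale quotients of \(X(\mu,b)_K\) by the groups \(I(\IQ)\cap g\mathsf K^pg^{-1}\), which are discrete and torsion-free in \(J_b(\IQ_p)\).
\end{assumption}

For PEL data this goes back to \cite[Theorem 6.30]{RZ}, whose argument applies to Siegel varieties at every prime. For Hodge type data, it holds at hyperspecial level with \(p>2\) by \cite[Corollary 7.2.16]{XZ}, and for Kisin--Pappas models at parahoric level under the hypotheses of \cite[\S5]{HZZ}.

The perfection of a connected component \(V\) of \(\Sh^b\) is then \(\Gamma\backslash X^\circ\). Here \(X^\circ\) is a connected component of \(X(\mu,b)_K\), and \(\Gamma\) is its stabilizer in some \(I(\IQ)\cap g\mathsf K^pg^{-1}\). This is the group \(\Gamma\) of Theorem \ref{main}.

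\begin{proof}[Proof of Theorem \ref{main}]
The map \(X^\circ\to V^{\mathrm{perf}}\) is a connected cover, Galois with group \(\Gamma\). A lift \(\tilde x\) of \(x\) gives an exact sequence
\[1\to\pefg(X^\circ,\tilde x)\to\pefg(V,x)\to\Gamma\to1,\]
in which the kernel is open. By Assumption \ref{uniformization}, \(\Pp\) is obtained from this \(\Gamma\)-torsor by pushout along \(\Gamma\subset J_b(\IQ_p)\). So \(\rho\), normalized using \(\tilde x\), has image \(\Gamma\) and kernel \(\pefg(X^\circ,\tilde x)\). Parts (1) and (2) now follow from Theorems \ref{positive} and \ref{negative}, as \(\efg(C_q)\) surjects onto \(\IZ_l\) for every prime \(l\neq p\).

In the exceptional case, \(\pefg(V,x)\) contains an infinite compact subgroup, so it is not discrete. For (3), it remains to show that \(\Gamma\) is free exactly when \(r\leq1\). After conjugating, we may assume that \(X^\circ\) is the image of a component of \(X(\Theta_{\mu,K})\). Let \(\Delta\) be the set of rational alcoves in this component. Let \(\Bb\) be the product of the buildings of those simple factors of \(J_b^\ad\) on which \(\mu\) is non-trivial; it is contractible of dimension \(r\). By Remark \ref{components} and Lemma \ref{length two}(1), \(\Delta\) is the product of the set of chambers of \(\Bb\) and a finite residue of type \(K\) in the other factors.

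Stabilizers in \(J_b(\IQ_p)\) of points of \(\Ff\) are compact. As \(\Gamma\) is discrete and torsion-free, it therefore acts properly and freely on \(\Bb\). The map \(\Delta\to X^\circ\) has finite fibres and closed discrete image, and \(V\) is of finite type, so \(\Gamma\backslash\Delta\) is finite. Thus \(\Gamma\) is the fundamental group of the compact aspherical complex \(\Gamma\backslash\Bb\). It is finitely presented, and free if \(r\leq1\). Finally, \(H^r(\Gamma,\IZ\Gamma)=H^r_c(\Bb,\IZ)\neq0\) by \cite[\S\S5, 6]{BoS}. So \(\Gamma\) has cohomological dimension \(r\), and is not free if \(r\geq2\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{siegel}]
The scheme \(V_{g,N}\) is connected by \cite[Theorem 7.3 and Corollary 8.4]{Oort}. The group \(G^\ad=\mathrm{PGSp}_{2g}\) is split, so the datum is not exceptional. The group \(J_b\) is the similitude group of a quaternionic hermitian form of rank \(g\), so \(r=\lfloor g/2\rfloor\). Use \(A\) as the basic point defining \(I\). By Remark \ref{components} and Lemma \ref{length two}(1), the locus of quasi-isogenies of height zero is connected, so it equals \(X^\circ\). Hence \(\Gamma\) consists of the \(p\)-power self-quasi-isogenies of \(A\) of height zero which preserve \(\eta\), and preserve \(\lambda\) up to a scalar. This scalar is a positive rational number and a unit at every prime, so it equals one. We conclude by Theorem \ref{main} and its proof.
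\end{proof}

\begin{example}
Consider a Picard modular surface at an odd inert prime, for which \(r=1\). There are three parahoric levels. At hyperspecial and at Iwahori level, the kernel of \(\rho\) is not topologically finitely generated. At the remaining maximal parahoric level, \(\rho\) is injective and \(\pefg(V,x)\) is a finitely generated free group, just as for the Siegel threefold.
\end{example}

We end by showing that the restriction to the basic stratum is necessary.

\begin{proposition}\label{non-basic}
Assume the Shimura datum is of PEL type A or C and \(K\) is hyperspecial. If \(V\) is a connected component of a non-basic Newton stratum \(\Sh^b\), then \(\rho\colon\pefg(V,x)\to J_b(\IQ_p)\) is not injective.
\end{proposition}
\begin{proof}
Central leaves in a non-basic stratum have pure positive dimension \cite[\S7]{Ham}. So \(V\) contains a smooth connected curve \(C\), over whose \(k\)-points the \(p\)-divisible group of the universal abelian scheme \(A\) is isomorphic to a fixed \(\mathbb X\). The image \(H\) of the profinite group \(\pefg(C)\) in \(\pefg(V)\) is compact.

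Suppose \(\rho\) is injective. Then \(H\) embeds in \(J_b(\IQ_p)\), so it has an open pro-\(p\) subgroup. For a prime \(l\neq p\), the monodromy of \(T_lA\) on \(C\) factors through \(H\), and its image has an open pro-\(l\) subgroup. So it is finite, and after replacing \(C\) by a finite \'etale cover, all \(l\)-power torsion of \(A\) is defined over \(k(C)\). By the Lang--N\'eron theorem, the \(k(C)/k\)-trace \(B\) of \(A\) has the same dimension as \(A\). After shrinking \(C\), we get an isogeny \(B\times C\to A\).

Thus each fibre \(A_y\), for \(y\in C(k)\), is the quotient of \(B\) by a subgroup scheme of fixed order. Its prime-to-\(p\) part has finitely many possibilities. Its \(p\)-part is killed by a fixed power \(p^m\), and is the kernel of an isogeny \(B[p^\infty]\to\mathbb X\). It depends only on the class of this isogeny in the finite group \(\Hom(B[p^\infty],\mathbb X)/p^m\). So the \(A_y\) fall into finitely many isomorphism classes. Each has finitely many polarizations of a given degree up to isomorphism \cite{NN}. Since the map from \(\Sh\) to the moduli space of polarized abelian varieties has finite fibres, \(C(k)\) is finite, which is absurd.
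\end{proof}

\end{document}
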